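\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}

\title[Noether normalization over an arbitrary ring]
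{Noether normalization with one extra variable\\
over an arbitrary ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a commutative ring and let $d\geq 1$. We prove that a
finitely generated $R$-algebra whose fibers have dimension at most $d$
is finite over a subalgebra generated by $d+1$ elements. No hypothesis
on $R$ is needed, and the bound is optimal for every $d$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $R$ be a commutative ring and let $A$ be a finitely generated
$R$-algebra whose fibers have dimension at most $d$. If $R$ is a field,
the normalization lemma of Noether \cite{N26}, in the form given by
Nagata \cite[\S14]{N62}, provides a finite morphism
\[
 \Spec A\longrightarrow\Aff^d_R.
\]
This fails over other rings, as the $\Z$-algebra
$\Z[1/2][T_1,\dots,T_d]$ shows. The problem is then to decide how many
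additional coordinates are needed. If $R$ is of finite type over a
field, the classical lemma shows that $\dim R$ additional coordinates
are enough. We prove that a single one is enough over every ring.

\begin{theorem}\label{main}
Let $R$ be a commutative ring, let $d\geq 1$, and let $A$ be a finitely
generated $R$-algebra such that
$\dim\bigl(A\otimes_R\kappa(\mathfrak p)\bigr)\leq d$ for every prime
ideal $\mathfrak p$ of $R$. Then there are $x_0,\dots,x_d\in A$ such
that $A$ is a finite module over $R[x_0,\dots,x_d]$. Equivalently,
there is a finite $R$-morphism
\[
 \Spec A\longrightarrow\Aff^{d+1}_R.
\]
\end{theorem}

The ring $R$ need not be noetherian or of finite dimension, and $A$
need not be flat or finitely presented. The number $d+1$ cannot be
lowered, even for the total space of a vector bundle on a smooth
complex affine variety. For quasi-finite algebras the theorem gives
two elements, and this too is optimal; see
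Proposition~\ref{optimal}. Thus the least number of elements that
works for all algebras with fibers of dimension at most $d$ is exactly
$\max\{d+1,2\}$, for every $d\geq 0$.

Earlier work on normalization in families keeps the classical number
of coordinates and restricts the base. Gabber--Liu--Lorenzini
\cite{GLL15} prove that a projective $R$-scheme with fibers of pure
dimension $d$ is finite over $\PP^d_R$, provided that every finite
$R$-algebra has torsion Picard group. They also show that this
condition on $R$ cannot be dropped.
Chinburg--Moret-Bailly--Pappas--Taylor \cite{CMPT17} obtain such
morphisms over a class of Dedekind rings that includes the rings of
integers of number fields, and Bruce--Erman \cite{BE19} give a
probabilistic proof over $\Z$ and $\F_q[t]$. Over a general base we
know of no earlier bound that depends on $d$ alone, even for $R$
smooth over $\C$. In fact no such bound exists for projective
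morphisms: for every $m$ there is a $\PP^1$-bundle over a smooth
affine variety $S$ with no finite $S$-morphism to $\PP^m_S$
(Proposition~\ref{optimal}(3)).

The finite morphism can be chosen with further properties. It can be
prescribed on a closed subscheme that is finite over $R$
(Corollary~\ref{interpolation}). For a separable extension of infinite
domains it can be made birational onto its image
(Corollary~\ref{birational}). In characteristic $p$ it can be made
unramified if $A$ is \'etale over $R[T_1,\dots,T_d]$
(Corollary~\ref{unramified}). The last statement is a relative form of
results of Kedlaya \cite{K05} and Achinger \cite{A17} over a field.

The proof begins with Nagata's substitution, which still gives a
\emph{quasi-finite} morphism $(t_1,\dots,t_d)$ to $\Aff^d_R$. By
Zariski's main theorem, $\Spec A$ is then open in a scheme $\Spec B$
that is finite over $\Aff^d_R$. The main point is to send the boundary
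of this open subset to infinity at the cost of one coordinate. We find
$u,v\in B$ that vanish on the boundary and satisfy $u\alpha+v\beta=1$
for some $\alpha,\beta\in A$, and we replace $t_1$ by the two functions
\[
 x_0=\alpha+v\,t_1^N,\qquad x_1=\beta-u\,t_1^N .
\]
They satisfy
\begin{equation}\label{introidentity}
 ux_0+vx_1=1,\qquad \beta x_0-\alpha x_1=t_1^N.
\end{equation}
Consider a valuation at which $R$ and $x_0,x_1,t_2,\dots,t_d$ are
integral. The first identity bounds the poles of $\alpha$ and $\beta$
by a fixed multiple of the pole of $t_1$. For large $N$, the second
identity then shows that $t_1$ has no pole. The theorem follows from
the valuative criterion for integrality.

\subsection*{Notation}
All rings are commutative with unit. A finitely generated $R$-algebra
$A$ has \emph{relative dimension at most $d$} if all fibers of
$\Spec A\to\Spec R$ have dimension at most $d$; empty fibers are
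allowed. It is \emph{quasi-finite} if this holds with $d=0$.
Capital letters $T_i$ denote indeterminates. For $x_1,\dots,x_m\in A$,
we write $R[x_1,\dots,x_m]$ for the subalgebra of $A$ that they
generate. We call the tuple $(x_1,\dots,x_m)$ \emph{normalizing} if
$A$ is finite over this subalgebra.

\section{Preliminaries}\label{prelim}

\subsection{Valuations}

By a valuation of a ring $A$ we mean a homomorphism from $A$ to a
field equipped with a Krull valuation of arbitrary rank. We write it
multiplicatively, as $a\mapsto|a|$. If $A$ is an $R$-algebra, an
\emph{$R$-valuation} of $A$ is a valuation with $|r|\leq 1$ for all
$r\in R$. For a tuple $x=(x_1,\dots,x_m)$ in $A$, put
\[
 \|x\|=\max\{1,|x_1|,\dots,|x_m|\}.
\]
The next two lemmas are standard. We include the proofs because our
rings may have zero divisors and need not be noetherian.

\begin{lemma}\label{growth}
Let $A$ be an $R$-algebra, let $x$ be a tuple in $A$, and let $b\in A$
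be integral over $R[x]$. There is an integer $c\geq 0$ such that
$|b|\leq\|x\|^c$ for every $R$-valuation of $A$.
\end{lemma}

\begin{proof}
Choose an equation $b^k+P_1(x)b^{k-1}+\dots+P_k(x)=0$, where the $P_i$
are polynomials over $R$, and let $c$ bound their degrees. Then
$|P_i(x)|\leq\|x\|^c$. If $|b|>\|x\|^c$, the term $b^k$ is strictly
larger than all the others, which is impossible.
\end{proof}

\begin{lemma}\label{criterion}
Let $A$ be a finitely generated $R$-algebra. A tuple $x$ in $A$ is
normalizing if and only if every $R$-valuation of $A$ with $\|x\|=1$
satisfies $|a|\leq 1$ for all $a\in A$.
\end{lemma}

\begin{proof}
The condition is necessary by Lemma~\ref{growth}. Suppose that $x$ is
not normalizing. As $A$ is finitely generated, some $a\in A$ is not
integral over $R[x]$. Let $C\subset A[1/a]$ be the subring generated by
$1/a$ and the image of $R[x]$. Then $1/a$ is not a unit of $C$, for
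otherwise clearing denominators would give an integral equation
for $a$. Choose a maximal ideal $\mathfrak m$ of $C$ containing $1/a$
and a minimal prime $\mathfrak q\subset\mathfrak m$. Since
$C\to A[1/a]$ is injective, there is a prime $\mathfrak q'$ of $A[1/a]$
over $\mathfrak q$. A valuation ring of $\kappa(\mathfrak q')$ that
dominates $(C/\mathfrak q)_{\mathfrak m}$ defines an $R$-valuation of
$A$ with $\|x\|=1$ and $|a|>1$.
\end{proof}

\subsection{Fiber dimension and quasi-finite algebras}\label{tools}

We use the following three results.

\smallskip
\noindent\textit{Semicontinuity} \cite[Tag~02FZ]{Stacks}.
For a morphism $X\to S$ of finite type, the set of points of $X$ at
which the fiber has local dimension at most $d$ is open.

\smallskip
\noindent\textit{B\'ezout's inequality} \cite[Example~12.3.1]{F98}.
Over an algebraically closed field, every irreducible component of a
subset of $\Aff^r$ defined by $s$ polynomials of degree at most
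$D$, where $D\geq 1$, has degree at most $D^s$.

\smallskip
\noindent\textit{Zariski's main theorem} \cite[Tag~00QB]{Stacks}.
If $A$ is a quasi-finite algebra over a ring $P$, there is a finite
$P$-subalgebra $B\subset A$ such that $\Spec A\to\Spec B$ is an open
immersion.

\smallskip
The first and the third of these hold without noetherian or finite
presentation hypotheses.

\section{A quasi-finite projection}\label{projection}

We use rapidly growing exponents, as in Nagata's proof of the
normalization lemma \cite[\S14]{N62}. Their size depends only on a
degree bound, so one choice works for all fibers at once.

\begin{proposition}\label{onestep}
Let $A$ be a finitely generated $R$-algebra of relative dimension at
most $d$, where $d\geq 1$. There is an element $t\in A$ such that $A$
has relative dimension at most $d-1$ over $R[T]$, where $T$ acts
by $t$.
\end{proposition}

\begin{proof}
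Put $S=\Spec R$ and write $A=R[T_1,\dots,T_r]/I$.

\medskip
\noindent\textit{Step 1: Reduction to finitely many equations.}
For a finitely generated ideal $I'\subset I$, let $W(I')$ be the set of
points of $V(I')$ at which the fiber of $V(I')\to S$ has local
dimension greater than $d$. By semicontinuity, $W(I')$ is closed in
$\Aff^r_S$, and it decreases as $I'$ increases. A polynomial ring over
a field is noetherian. Hence, for each $s\in S$, some $V(I')$ has the
same fiber over $s$ as $V(I)$, and then $W(I')$ has no point over $s$.
The intersection of all the $W(I')$ is therefore empty. Since
$\Aff^r_S$ is quasi-compact, some $W(I')$ is empty.

For this ideal, $R[T_1,\dots,T_r]/I'$ has relative dimension at
most $d$. The assertion passes to quotients, so we may assume that $I$
is finitely generated. By B\'ezout's inequality, there is then an
integer $\delta\geq 1$ that bounds the degrees of all irreducible
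components of all geometric fibers of $\Spec A\to S$.

\medskip
\noindent\textit{Step 2: Choice of the function.}
Put $e=\delta+1$, and let $t\in A$ be the class of
\[
 T_1^{e}+T_2^{e^2}+\dots+T_r^{e^r}.
\]
Let $V$ be an irreducible component of positive dimension of a
geometric fiber. We claim that $t$ is not constant on $V$.

Cutting $V$ with general hyperplanes, we find an irreducible curve
$\Gamma\subset V$ of degree at most $\delta$. On the smooth projective
model of $\Gamma$, each $T_i$ has at most $\delta$ poles, counted with
multiplicity. Some $T_i$ is not constant on $\Gamma$, and so has a pole
at a point $P$. Let $j$ be the largest index such that $T_j$ has a pole
at $P$. Then $T_j^{e^j}$ has a pole of order at least $e^j$ at $P$.
For $i<j$, the pole of $T_i^{e^i}$ has order at most
$\delta e^{j-1}<e^j$, and the terms with $i>j$ are regular at $P$.
Thus $t$ has a pole at $P$, which proves the claim.

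It follows that every level set of $t$ on $V$ has dimension at most
$\dim V-1\leq d-1$. Components of dimension zero satisfy the same
bound, since $d\geq 1$. Hence all geometric fibers of
$t\colon\Spec A\to\Aff^1_S$ have dimension at most $d-1$.
\end{proof}

\begin{corollary}\label{quasifinite}
Let $A$ be a finitely generated $R$-algebra of relative dimension at
most $d$. There are $t_1,\dots,t_d\in A$ such that $A$ is quasi-finite
over $R[t_1,\dots,t_d]$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{onestep} successively over $R$, $R[T_1]$,
\dots, $R[T_1,\dots,T_{d-1}]$.
\end{proof}

\section{Sending the boundary to infinity}\label{boundary}

\subsection{A unimodular pair vanishing on the boundary}

Let $B\subset A$ be rings such that $\Spec A\to\Spec B$ is an open
immersion. Its image is quasi-compact, so it has the form
$D(b_1)\cup\dots\cup D(b_r)$ with $b_j\in B$. The elements $b_j$
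generate the unit ideal of $A$, and $B[1/b_j]=A[1/b_j]$ for each $j$.
Put
\[
 J=b_1B+\dots+b_rB.
\]
This is an ideal of $B$, and we regard it as an additive subgroup
of $A$. For $a\in A$, we have $b_j^ma\in B$ for all $j$ and all large
$m$. Consequently,
\begin{equation}\label{absorb}
 \text{for every $a\in A$, we have $J^ea\subset J$ for all large $e$.}
\end{equation}

The proof of the next lemma alternates two operations on a unimodular
pair: raising one entry to a power, and adding to it a multiple of the
other. Both are familiar from the calculus of Mennicke symbols
\cite{BMS67}.

\begin{lemma}\label{pair}
There are $u,v\in J$ with $uA+vA=A$.
\end{lemma}

\begin{proof}
For $0\leq j\leq r$, put $\fa_j=b_1A+\dots+b_jA$. Thus $\fa_0=0$ and
$\fa_r=A$. By descending induction on $j$, we construct $f,g\in A$
such that
\begin{equation}\label{induction}
 fA+gA=A,\qquad f\in J+\fa_j,\qquad g\in J.
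\end{equation}
The case $j=0$ is the lemma. For $j=r$, take $f=1$ and $g=0$.

Suppose that \eqref{induction} holds for some $j\geq 1$. Put $b=b_j$
and write
\[
 f\equiv\varepsilon+bw\pmod{\fa_{j-1}},
 \qquad \varepsilon\in J,\quad w\in A.
\]
We choose three integers $M,m,n$, in this order. First, by
\eqref{absorb}, choose $M\geq 1$ with $b^Mf\in J$. Next choose
$m\geq M$ so large that
\[
 \varepsilon^{m-i}(bw)^if\in J\qquad(0\leq i<M).
\]
This is again possible by \eqref{absorb}, because the finitely many
elements $(bw)^if$ with $i<M$ do not depend on $m$. In the binomial
expansion of $(\varepsilon+bw)^mf$, the terms with $i<M$ therefore lie
in $J$, and the remaining terms are multiples of $b^Mf$. Hence there
are $\eta\in J$ and $\lambda\in A$ such that
\begin{equation}\label{expansion}
 f^{m+1}\equiv\eta+\lambda b^Mf\pmod{\fa_{j-1}}.
\end{equation}
Finally, since $g\in J$, we can choose $n\geq 1$ with
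$\lambda g^n\in J$. Put
\[
 g'=g^n+b^Mf,\qquad f'=f^{m+1}-\lambda g'.
\]
Then $g'\in J$, and \eqref{expansion} gives
\[
 f'\equiv\eta-\lambda g^n\pmod{\fa_{j-1}},
\]
so $f'\in J+\fa_{j-1}$. A prime ideal of $A$ containing $f'$ and $g'$
would contain $f$, and then also $g$. Thus $f'A+g'A=A$, and $(f',g')$
satisfies \eqref{induction} for $j-1$.
\end{proof}

\subsection{Replacing one coordinate by two}

\begin{proposition}\label{twoelements}
Let $A$ be a finitely generated algebra over a ring $R'$, and suppose
that $A$ is quasi-finite over $R'[t]$ for some $t\in A$. Then there are
$x_0,x_1\in A$ such that $A$ is finite over $R'[x_0,x_1]$.
\end{proposition}

\begin{proof}
By Zariski's main theorem, there is a subalgebra $B\subset A$, finite
over $R'[t]$, such that $\Spec A\to\Spec B$ is an open immersion.
Take $J\subset B$ as above and $u,v\in J$ as in Lemma~\ref{pair}.
Choose $\alpha,\beta\in A$ with
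\[
 u\alpha+v\beta=1.
\]

\medskip
\noindent\textit{Step 1: A pole bound.}
Let $a\in A$. By \eqref{absorb}, there is an integer $e$ such that
$u^ea$ and $v^ea$ lie in $B$. Both are integral over $R'[t]$. By
Lemma~\ref{growth}, there is an integer $c(a)\geq 0$ such that
\[
 \max\{|u|,|v|\}^e\,|a|\leq\|t\|^{c(a)}
\]
for every $R'$-valuation of $A$. In particular, for every such
valuation,
\begin{equation}\label{polebound}
 \max\{|u|,|v|\}\geq 1
 \quad\Longrightarrow\quad
 |a|\leq\|t\|^{c(a)}\ \text{ for all }a\in A.
\end{equation}

\medskip
\noindent\textit{Step 2: Construction of $x_0$ and $x_1$.}
Put $c=\max\{c(\alpha),c(\beta)\}$ and $N=c+1$. Define
\[
 x_0=\alpha+v\,t^N,\qquad x_1=\beta-u\,t^N.
\]
From $u\alpha+v\beta=1$ we obtain
\begin{equation}\label{identities}
 ux_0+vx_1=1,\qquad \beta x_0-\alpha x_1=t^N.
\end{equation}

\medskip
\noindent\textit{Step 3: Finiteness.}
Consider an $R'$-valuation of $A$ with $|x_0|\leq 1$ and
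$|x_1|\leq 1$. The first identity in \eqref{identities} gives
$\max\{|u|,|v|\}\geq 1$, so \eqref{polebound} applies. The second
identity gives
\[
 |t|^{c+1}\leq\max\{|\alpha|,|\beta|\}\leq\|t\|^{c}.
\]
This is impossible if $|t|>1$. Hence $\|t\|=1$, and \eqref{polebound}
shows that $|a|\leq 1$ for all $a\in A$. By Lemma~\ref{criterion}, the
pair $(x_0,x_1)$ is normalizing over $R'$.
\end{proof}

\section{Finite projections}\label{finite}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Corollary~\ref{quasifinite}, there are $t_1,\dots,t_d\in A$ such
that $A$ is quasi-finite over $R[t_1,\dots,t_d]$. Since $d\geq 1$, we
can apply Proposition~\ref{twoelements} with $R'=R[t_2,\dots,t_d]$ and
$t=t_1$. We obtain $x_0,x_1\in A$ such that $A$ is finite over
$R[x_0,x_1,t_2,\dots,t_d]$.
\end{proof}

\subsection{Projections with additional properties}

In this subsection, $R$, $A$ and $d$ are as in Theorem~\ref{main}.
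Put $S=\Spec R$ and $X=\Spec A$.

\begin{lemma}\label{perturb}
Let $x=(x_0,\dots,x_d)$ be normalizing, and let $W\subset A$ be a
finitely generated $R$-submodule. There is an integer $c\geq 0$ such
that the tuple
\[
 (x_0^N+w_0,\dots,x_d^N+w_d)
\]
is normalizing for all $N>c$ and all $w_0,\dots,w_d\in W$.
\end{lemma}

\begin{proof}
Applying Lemma~\ref{growth} to generators of $W$, we find $c$ such that
$|w|\leq\|x\|^c$ for all $w\in W$ and all $R$-valuations. Put
$y_i=x_i^N+w_i$ with $N>c$. If $\|x\|=|x_i|>1$, then
$|y_i|=\|x\|^N>1$. Thus $\|y\|=1$ implies $\|x\|=1$, and
Lemma~\ref{criterion} applies.
\end{proof}

\begin{corollary}\label{interpolation}
Let $Z\subset X$ be a closed subscheme that is finite over $S$. Every
$S$-morphism $Z\to\Aff^{d+1}_S$ extends to a finite $S$-morphism
$X\to\Aff^{d+1}_S$.
\end{corollary}

\begin{proof}
Take a normalizing tuple $(x_0,\dots,x_d)$. Choose monic polynomials
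$P_i\in R[T]$ of positive degree such that $P_i(x_i)$ restricts to zero
on $Z$. The tuple $(P_i(x_i))_i$ is still normalizing. Let $w_i\in A$
lift the coordinates of the given morphism. By Lemma~\ref{perturb},
the functions $P_i(x_i)^N+w_i$ define a finite extension for
large $N$.
\end{proof}

\begin{corollary}\label{birational}
Suppose that $R\subset A$ are infinite domains and that $\Frac A$ is
separable over $K=\Frac R$. Then there is a finite $S$-morphism
$X\to\Aff^{d+1}_S$ that is birational onto its image. In particular,
if $A$ is normal and the generic fiber has dimension $d$, then $X$ is
the normalization of an integral closed subscheme of codimension one
in $\Aff^{d+1}_S$.
\end{corollary}

\begin{proof}
We combine Lemma~\ref{perturb} with the classical argument of general
projection. Let $a_1,\dots,a_r$ generate $A$, and let
$(x_0,\dots,x_d)$ be normalizing. Fix $N$ such that the functions
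\[
 y_i=x_i^N+\sum_{j=1}^r\lambda_{ij}a_j\qquad(0\leq i\leq d)
\]
form a normalizing tuple for every matrix $\lambda=(\lambda_{ij})$
over $R$.

By separability, the geometric generic fiber $X_{\overline K}$ is
reduced, so it has a smooth closed point $P$. Let $\lambda$ vary over
the matrices with entries in $\overline K$. For a closed point
$Q\neq P$, the vector $(a_j(Q)-a_j(P))_j$ is nonzero. Hence the
equation $y(Q)=y(P)$ defines an affine subspace of codimension $d+1$
in the space of matrices. The same holds for the equation $dy(\xi)=0$,
where $\xi$ is a nonzero tangent vector at $P$. Both $Q$ and $\xi$
vary in families of dimension at most $d$. Thus, for $\lambda$ outside
a proper closed subset, the scheme-theoretic fiber of $y$ over $y(P)$
is the reduced point $P$. Since $R$ is infinite, we can choose such a
matrix with entries in $R$.

Put $A_K=A\otimes_RK$. By Nakayama's lemma, the finite $K[y]$-module
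$A_K/K[y]$ vanishes near the image of $P$. As $K[y]$ is a domain, this
module is torsion, and so $\Frac A=K(y)$. If the generic fiber has
dimension $d$, the kernel of $R[T_0,\dots,T_d]\to A$ is a prime ideal
of height one. This gives the last assertion.
\end{proof}

\begin{corollary}\label{unramified}
Suppose that $R$ is an $\F_p$-algebra and that $X$ admits an
unramified $S$-morphism to $\Aff^{d+1}_S$. Then it admits a finite
unramified $S$-morphism to $\Aff^{d+1}_S$. This applies in particular
if $X$ is \'etale over $\Aff^d_S$.
\end{corollary}

\begin{proof}
Let $w_0,\dots,w_d$ be the coordinates of the given morphism, so that
the $dw_i$ generate $\Omega_{A/R}$. As in \cite{K05,A17}, we perturb
them by $p$-th powers: apply Lemma~\ref{perturb} with $N$ divisible
by $p$. Then $d(x_i^N+w_i)=dw_i$ for all $i$.
\end{proof}

\section{Optimality}\label{sharp}

\begin{example}
The $\Z$-algebra $A=\Z[1/2][T_1,\dots,T_d]$ has no normalizing tuple
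$(y_1,\dots,y_d)$. Indeed, such elements would be algebraically
independent over $\Q$, and $1/2$ is not integral over a polynomial
ring over $\Z$.
\end{example}

In this example one fiber is empty. We now give examples over smooth
varieties, including one in which every fiber is an affine space.
Let $S_n$ be the complex variety of idempotent matrices of size $n+1$
and rank one. It is smooth and affine, and taking the image of a
matrix makes it a torsor under a vector bundle over $\PP^n$; this is
Jouanolou's construction \cite{J73}. Let $L$ be the pullback of
$\OO(1)$ and put $\ell=c_1(L)$. Homotopy invariance of Chow groups
gives
\[
 \CH^*(S_n)=\Z[\ell]/(\ell^{n+1}).
\]
For $n\geq 1$, the group $\Pic(S_n)$ is thus infinite cyclic and
generated by $L$.

\begin{proposition}\label{optimal}
Let $n\geq 1$ and put $S=S_n$.
\begin{enumerate}
\item For $1\leq d\leq n$, the total space of $L^{\oplus d}$ has no
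finite $S$-morphism to $\Aff^d_S$.
\item Let $Y$ be the total space of $L$, and let $U\subset Y$ be the
complement of the zero section. Then $U$ is affine and quasi-finite
over $Y$, but it has no finite $Y$-morphism to $\Aff^1_Y$.
\item For $m<n$, the bundle $\PP(\OO\oplus L)$ has no finite
$S$-morphism to $\PP^m_S$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $V$ be the total space, and suppose that
$\varphi\colon V\to\Aff^d_S$ is finite. Both varieties are smooth and
irreducible of the same dimension, so $\varphi$ is flat and surjective.
Let $Z$ be the inverse image of the zero section. It is finite of some
degree $\mu>0$ over $S$. The zero section of $\Aff^d_S$ is rationally
equivalent to zero, so $[Z]=0$ in $\CH^d(V)$.

Let $\overline V$ be the projective completion of $V$, and let $h$ be
the class of the hyperplane at infinity. By the projective bundle
formula \cite[Theorem~3.3 and Example~8.3.4]{F98},
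$\CH^*(\overline V)$ is free over $\CH^*(S)$ on $1,h,\dots,h^d$, and
$h(h+\ell)^d=0$. The scheme $Z$ is closed in $\overline V$. Its class
pushes forward to $\mu[S]$, so it has the form
\[
 [Z]=\mu(h+\ell)^d+\sum_{i<d}\gamma_ih^i,
 \qquad \gamma_i\in\CH^{d-i}(S).
\]
Since $Z$ does not meet the hyperplane at infinity, we have
$h\cdot[Z]=0$, and hence all $\gamma_i$ vanish. Restricting to $V$
gives $\mu\ell^d=0$ in $\CH^d(V)=\CH^d(S)$. This contradicts
$d\leq n$.

(2) The scheme $U$ is a $\mathbb G_m$-torsor over $S$, so it is affine.
If a function $f$ on $U$ defines a finite morphism to $\Aff^1_Y$, then
its graph is closed in $\Aff^1_Y$. In particular, $f$ is not regular
on $Y$. It therefore has a pole of some order $e\geq 1$ along the zero
section, and its leading coefficient is a nonzero section of
$L^{\otimes e}$. As $L^{\otimes e}$ is nontrivial, this section
vanishes at a point $s\in S$, which we regard as a point of the zero
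section. In the factorial ring $\OO_{Y,s}$, let $z$ be an equation of
the zero section and write $f=g/z^e$. Then $z$ does not divide $g$,
and $g(s)=0$. The polynomial $z^eT-g$ is prime in $\OO_{Y,s}[T]$, so
it defines the closure of the graph over $\Spec\OO_{Y,s}$. This
closure contains $\{s\}\times\Aff^1$, a contradiction.

(3) Suppose that there is such a morphism, and let $M$ be the pullback
of $\OO(1)$. Then $c_1(M)^{m+1}=0$, and $M$ has degree $a>0$ on the
fibers over $S$. The restrictions of $M$ to the two sections given by
the summands $\OO$ and $L$ differ by $L^{\otimes\pm a}$. One of them is
therefore $L^{\otimes b}$ with $b\neq 0$. We obtain
$b^{m+1}\ell^{m+1}=0$, which contradicts $m<n$.
\end{proof}

\begin{remark}\label{homogeneous}
For a graded algebra, the elements in Theorem~\ref{main} cannot in
general be taken homogeneous. Let $R=\OO(S_n)$ and let $A$ be the
symmetric algebra of $L$. A normalizing tuple of homogeneous elements
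of positive degree is a family of sections of positive powers of $L$
without a common zero. The product of their first Chern classes then
vanishes, so the tuple has at least $n+1$ entries. By
Theorem~\ref{main}, two inhomogeneous elements suffice for every $n$.
\end{remark}

\begin{thebibliography}{CMPT17}

\bibitem[A17]{A17}
P.~Achinger,
\emph{Wild ramification and $K(\pi,1)$ spaces},
Invent. Math. \textbf{210} (2017), 453--499.

\bibitem[BMS67]{BMS67}
H.~Bass, J.~Milnor, and J.-P.~Serre,
\emph{Solution of the congruence subgroup problem for $SL_n$
$(n\geq 3)$ and $Sp_{2n}$ $(n\geq 2)$},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{33} (1967), 59--137.

\bibitem[BE19]{BE19}
J.~Bruce and D.~Erman,
\emph{A probabilistic approach to systems of parameters and Noether
normalization},
Algebra Number Theory \textbf{13} (2019), 2081--2102.

\bibitem[CMPT17]{CMPT17}
T.~Chinburg, L.~Moret-Bailly, G.~Pappas, and M.~J.~Taylor,
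\emph{Finite morphisms to projective space and capacity theory},
J. Reine Angew. Math. \textbf{727} (2017), 69--84.

\bibitem[F98]{F98}
W.~Fulton,
\emph{Intersection theory}, 2nd ed.,
Springer-Verlag, Berlin, 1998.

\bibitem[GLL15]{GLL15}
O.~Gabber, Q.~Liu, and D.~Lorenzini,
\emph{Hypersurfaces in projective schemes and a moving lemma},
Duke Math. J. \textbf{164} (2015), 1187--1270.

\bibitem[J73]{J73}
J.-P.~Jouanolou,
\emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie
alg\'ebrique},
Algebraic $K$-theory I, Lecture Notes in Math., vol.~341,
Springer, Berlin, 1973, pp.~293--316.

\bibitem[K05]{K05}
K.~S.~Kedlaya,
\emph{More \'etale covers of affine spaces in positive characteristic},
J. Algebraic Geom. \textbf{14} (2005), 187--192.

\bibitem[N62]{N62}
M.~Nagata,
\emph{Local rings},
Interscience Tracts in Pure and Applied Mathematics, no.~13,
Interscience, New York, 1962.

\bibitem[N26]{N26}
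E.~Noether,
\emph{Der Endlichkeitssatz der Invarianten endlicher linearer Gruppen
der Charakteristik $p$},
Nachr. Ges. Wiss. G\"ottingen (1926), 28--35.

\bibitem[Stacks]{Stacks}
The Stacks Project Authors,
\emph{The Stacks project},
\url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
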